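\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{physrmk}[thm]{Physical Remark}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fsl}{\mathfrak{sl}}
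\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\sB}{\mathsf B}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\oV}{\overline{\mathbb V}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Graded unitarity at boundary admissible level]{On the graded unitarity of boundary admissible vertex algebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ardehali, Beem, Lemos, and Rastelli conjectured that affine vertex algebras at boundary admissible level are graded unitary with respect to an explicit \emph{standard filtration}. We prove this conjecture, and its converse, in type $A$ and in every rank: for real noncritical $k$, the standard filtration makes $L_k(\fsl_N)$ graded unitary if and only if $k=-N+N/q$ with $q$ a positive integer coprime to $N$. At these levels graded unitarity also determines the filtration. We deduce graded unitarity of all $(N,N+q)$ minimal models of the $\CW_N$ algebras. The two families are the vertex algebras attached to the Argyres--Douglas theories $D_q({\rm SU}(N))$ and $(A_{N-1},A_{q-1})$. The proof first constructs a filtration with the required positivity. It then identifies this filtration by means of a Nakano-type vanishing theorem for the anomalous semi-infinite complex and the structure of Weyl modules at the critical level.
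\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Schur operators of a four-dimensional $\mathcal N=2$ superconformal field theory (SCFT) form a vertex operator algebra (VOA) \cite{BLL}. Their ${\rm SU}(2)_R$ charges give this VOA a good filtration, the $\mathfrak R$-filtration \cite{BR}. The invariant Hermitian form of the VOA is indefinite, but unitarity in four dimensions prescribes its signs: after the filtration has been split orthogonally, the form must be definite on each summand, with a sign that alternates with $R$. Ardehali, Beem, Lemos, and Rastelli \cite{ABLR} axiomatized this property under the name \emph{graded unitarity}.

Beem and Garner \cite{BG} proved that graded unitarity is preserved by conformal gauging. Since it holds for free fields, their theorem accounts for every Lagrangian SCFT. It leaves open the isolated, strongly coupled theories, which are not gaugings of anything simpler. Two basic families of these are the Argyres--Douglas theories $D_q({\rm SU}(N))$ and $(A_{N-1},A_{q-1})$ with $\gcd(N,q)=1$. Their VOAs have been identified in \cite{XYY,CS} as the simple affine algebra $L_{-N+N/q}(\fsl_N)$ and the simple principal W-algebra $\CW_{-N+N/(N+q)}(\fsl_N)$. Levels of this form are called \emph{boundary admissible}.

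There is a natural guess for the $\mathfrak R$-filtration in these cases, supported by computations of Macdonald indices \cite{Son,XY}. Currents are given weight one, and a Casimir field or W-generator of conformal weight $d$ is given weight $d-1$. This is the \emph{standard filtration}. Assuming it, the signs of Kac determinants exclude most values of the level or central charge. That analysis was carried out in \cite{ABLR} for the Virasoro algebra and for $\fsl_N$ with $N\leqslant4$, by Beem and Kulkarni \cite{BK} for $\CW_3$, and by Kulkarni \cite{Kul} for all simply-laced affine algebras. For $\fsl_N$ with $N$ prime only the boundary admissible levels survive, while for composite $N$ infinitely many other levels were not excluded. These are necessary conditions. Positivity of the whole form at boundary admissible level was conjectured in \cite{ABLR}. Popov has shown that the conjecture for $\fsl_2$ implies its Virasoro counterpart; see the account in \cite[Section 1]{Kul}.

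Our main result proves the conjecture for $\fsl_N$ and completes the classification. Throughout, the conjugation is the one attached to the compact real form, as it is in four dimensions.

\medskip\noindent\textbf{Theorem} (Theorems \ref{thm:main} and \ref{thm:converse})\textbf{.}
\textit{Let $N\geqslant2$ and let $k\neq-N$ be real. The standard filtration makes $L_k(\fsl_N)$ a graded-unitary vertex algebra if and only if $k=-N+N/q$ for a positive integer $q$ coprime to $N$. In that case it is the only graded-unitary filtration whose first step $\mathfrak R_1$ contains the currents.}

\medskip\noindent
The last assertion answers, for these algebras, the question of whether graded unitarity fixes the $\mathfrak R$-filtration \cite{ABLR,KLS}. Combining the theorem with the coset construction gives the second family.

\medskip\noindent\textbf{Theorem} (Theorem \ref{thm:W})\textbf{.}
\textit{For coprime $N\geqslant2$ and $q\geqslant1$, the simple W-algebra $\CW_{-N+N/(N+q)}(\fsl_N)$ is graded unitary with respect to the filtration in which the generator of conformal weight $d$ has weight $d-1$.}

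\medskip
We do not test the standard filtration for positivity directly. In Section \ref{sec:modules} we use Kostant's Laplacian to construct, at any real level, the unique filtration $F$ that has the right signs and is compatible with the currents. The induction is modeled on the Kac--Peterson proof of unitarity for integrable modules \cite{KP}, and the sign rule is the one conjectured by Schmid and Vilonen for Hodge filtrations \cite{SV}. In general $F$ need not respect the operator product, and the real problem is to show that it equals the standard filtration. For this we also need a vanishing theorem. It comes from the K\"ahler identities of \cite{FGZ,BG} when the gauge anomaly is not cancelled, in the spirit of Teleman's Nakano identity \cite{Tel}.

In Section \ref{sec:critical} we show that $\gr^FL_k(\fg)$ is assembled from modules $E_\lambda$, indexed by dominant weights, that are degenerations of dual Weyl modules at the critical level. The inputs are theorems of Frenkel and Gaitsgory \cite{FG1,FG2} and of Fishel, Grojnowski, and Teleman \cite{FGT}. The contribution of $\lambda=0$ is the part generated by currents and Casimir fields. In Section \ref{sec:support} we show that the other $E_\lambda$ describe moving insertions charged under the center of ${\rm SL}_N$, which a boundary admissible algebra cannot support. This step adapts the spectral characters of Chari and Moura \cite{CM}, and the overall strategy was suggested by Haiman's proof of the operator conjecture for diagonal harmonics \cite{Hai}. The theorems are proved in Section \ref{sec:main}.

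Our methods do not settle the following questions.
\begin{enumerate}
\item Are boundary admissible affine algebras graded unitary outside type $A$? Sections \ref{sec:modules} and \ref{sec:critical} apply to every simple $\fg$, but Section \ref{sec:support} uses that no fundamental weight lies in the root lattice.
\item Does Drinfel'd--Sokolov reduction for an arbitrary nilpotent element preserve graded unitarity?
\item Is the filtration of Theorem \ref{thm:W} also forced by graded unitarity?
\end{enumerate}

\section{Graded-unitary modules for affine Lie algebras}\label{sec:modules}

In this section and the next, $\fg$ is any simple Lie algebra. Let $J^a$ be an orthonormal basis of $\mathrm i\fg_c$, where $\fg_c$ is the compact form, so that
\[
[J^a_m,J^b_n]=\mathrm if^{abc}J^c_{m+n}+km\,\delta^{ab}\delta_{m+n,0}~.
\]
The level $k$ is real, and $\kappa=k+h^\vee$. We write $\gamma_\mu$ for the eigenvalue of $\sum_aJ^aJ^a$ on the irreducible representation $V_\mu$. A vector in the $V_\mu$-isotypic part of a module has \defterm{type} $\mu$. We also say that it has type $\leqslant\gamma$ when $\gamma_\mu\leqslant\gamma$, and similarly for $<$, $=$, and $>$. We denote by $\VV_\lambda$ the Weyl module induced from $V_\lambda$ and by $\LL_\lambda$ its simple graded quotient. They are graded by \defterm{depth}, with $V_\lambda$ in depth zero. In particular $\VV_0=V^k(\fg)$ and $\LL_0=L_k(\fg)$.

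\subsection{Graded unitarity and the standard filtration}

\begin{dfn}
Let $M=\bigoplus_{n\geqslant0}M_n$ be an orthogonal sum of finite-dimensional spaces with a Hermitian form $\{-,-\}$. An increasing filtration $F$ of $M$ is \defterm{polarized} if there is an orthogonal decomposition $M=\bigoplus_{R\geqslant0}M^R$ into graded subspaces such that $F_p=\bigoplus_{R\leqslant p}M^R$ and $(-1)^R\{-,-\}$ is positive-definite on $M^R$.
\end{dfn}

We write $X^*$ for the adjoint with respect to $\{-,-\}$ and $X^\dagger$ for the adjoint with respect to the resulting positive form. If $X$ has $R$-degree $j$, then $X^*=(-1)^jX^\dagger$.

A filtration of a vertex algebra is \defterm{good} if $|0\rangle\in F_0$ and, for $x\in F_p$ and $y\in F_{p'}$, the product $x_{(n)}y$ lies in $F_{p+p'}$ for all $n$ and in $F_{p+p'-1}$ for $n\geqslant0$. For a purely even, $\Z$-graded VOA with conjugation $\rho$ and invariant bilinear form $(-,-)$, the definition of \cite{ABLR,BG} reads as follows: a \defterm{graded-unitary} structure is a $\rho$-stable good filtration that is polarized by $\{x,y\}=(\rho(x),y)$. On $L_k(\fg)$ we take $\rho(J^a)=-J^a$. Then $\{-,-\}$ is the Shapovalov form, with $(J^a_m)^*=J^a_{-m}$.

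Set $\fu=t^{-1}\fg[t^{-1}]$, $\fp=\fg[t,t^{-1}]/\fg[t]$, and $\CO=\Sym\fp$. Thus $\CO$ is the associated graded of $V^k(\fg)=U(\fu)$ for the PBW filtration. Let $p_i$ be homogeneous generators of $(\Sym\fg)^\fg$, of degrees $d_i$, and let $p_{i,j}\in\CO$ be their $j$th derivatives. By \cite{FF} there are $\fg$-invariant vectors $T_i\in U(\fu)$, of depth $d_i$ and with symbol $p_i$, whose derivatives $T_{i,j}$ freely generate the center at the critical level. We use the same vectors at every level.

\begin{dfn}[\cite{ABLR}]
The \defterm{standard filtration} $\fS$ of $L_k(\fg)$ is defined as follows. Give $J^a$ weight $1$ and $T_i$ weight $d_i-1$. Then $\fS_p$ is spanned by the monomials of total weight at most $p$ in the modes $J^a_{(-m)}$ and $T_{i,(-m)}$, $m>0$, applied to $|0\rangle$.
\end{dfn}

Two vectors with symbol $p_i$ differ by an element of $\fS_{d_i-1}$. It follows that $\fS$ does not depend on the choice of Casimir fields and is $\rho$-stable. The next lemma is due to Kulkarni \cite[Section 3.1]{Kul}; we include a short proof.

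\begin{lem}
The standard filtration is good.
\end{lem}

\begin{proof}
By Li's criterion \cite[Section 4]{Li}, it suffices to check the products $x_{(n)}y$, $n\geqslant0$, of the generators. For two currents this is clear. The vector $J^a_nT_i$ is zero or has depth less than $d_i$, so it lies in $\fS_{d_i-1}$. Finally, write $T_{i,(n)}T_{i'}=\sum_a\kappa^av_a$, where $v_a\in U(\fu)$ has PBW degree at most $d_i+d_{i'}-1-a$. Here $v_0=0$, and $v_1$ is a Poisson bracket in the center at the critical level. So $v_1$ is a scalar or has its symbol in the ideal generated by the $p_{i,j}$. Hence every $v_a$ lies in $\fS_{d_i+d_{i'}-3}$.
\end{proof}

\subsection{The canonical filtration from Kostant's Laplacian}

\begin{dfn}
A \defterm{graded-unitary module} is a graded $\widehat\fg$-module with a Hermitian form satisfying $(J^a_m)^*=J^a_{-m}$ and a polarized filtration satisfying $\fg[t]F_p\subseteq F_p$ and $\widehat\fg F_p\subseteq F_{p+1}$.

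A \defterm{Higgs module} is a $\fg$-locally finite module $Y$ over $\fg[t]\ltimes\fp$, with $\fp$ abelian, bigraded by depth $n\geqslant0$ and $R$-degree $r\geqslant0$. The element $J^a_m\in\fg[t]$ has bidegree $(-m,0)$ and $J^a_{-m}\in\fp$ has bidegree $(m,1)$. We write $Y_r$ for the $\fg[t]$-module in $R$-degree $r$, and $Y\langle n,r\rangle$ for the shift of $Y$ upwards by $(n,r)$.
\end{dfn}

Tensor products of graded-unitary modules are graded unitary, and the associated graded of a graded-unitary module is a Higgs module. To a Higgs module, or a complex of them, we attach a Chevalley complex, a Koszul complex, and their combination:
\[
\sC(Y)=C^\bullet(t\fg[t];Y)~,\qquad\sK(Y)=\Lambda^{-\bullet}\fp\otimes Y~,\qquad\sB(Y)=\sC(\sK(Y))^\fg~.
\]
Only finitely many exterior monomials occur in each depth. These functors therefore preserve quasi-isomorphisms and direct sums, and the associated spectral sequences converge.

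Let $M$ be $\VV_\lambda$ or $\LL_\lambda$, and let $C_i(M)=\Lambda^i\fu\otimes M$ be the chain complex of $\fu$, with differential $\pd$. Its formal adjoint $\pd^*$ is the cochain differential of $t\fg[t]$; here the $J^a_{-m}$ are orthonormal in $\fu$. On the part of $C_\bullet(M)$ of depth $n$ and type $\mu$, Kostant's formula \cite[Section 3.4]{Kum} reads
\begin{equation}\label{eq:Kostant}
\pd\pd^*+\pd^*\pd=\eps~,\qquad\eps=\kappa n+\tfrac12(\gamma_\lambda-\gamma_\mu)~.
\end{equation}
The identity is polynomial in $k$, so it follows at every level from the integrable case.

Suppose that $\LL_\lambda$ is graded unitary. Then $\pd=\pd_0+\pd_1$ with $\pd_j$ of $R$-degree $j$, and $\pd^*=\pd_0^\dagger-\pd_1^\dagger$. Moreover $\sC(\gr\LL_\lambda)=(C_\bullet,\pd_0^\dagger)$ and $\sK(\gr\LL_\lambda)=(C_\bullet,\pd_1)$. Put $\Delta_j=[\pd_j,\pd_j^\dagger]$, all brackets being graded.

\begin{prop}\label{prop:window}
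Suppose that $\LL_\lambda$ is graded unitary, and fix a depth $n$ and a type $\mu$.
\begin{itemize}
\item[(i)] If $\eps>0$, then $\pd_0$ and $\pd_0^\dagger$ are exact.
\item[(ii)] If $\eps<0$, then $\pd_1$ and $\pd_1^\dagger$ are exact.
\item[(iii)] If $\eps=0$, then the $R$-graded space $\ker\Delta_0=\ker\Delta_1$ represents the homology of each of $\pd$, $\pd_j$, and $\pd_j^\dagger$. For $n>0$ it meets $C_0$ trivially.
\end{itemize}
\end{prop}

\begin{proof}
The homogeneous components of \eqref{eq:Kostant} give $[\pd_1,\pd_0^\dagger]=0$ and $\Delta_0=\Delta_1+\eps$. Hence also $[\pd,\pd^\dagger]=\Delta_0+\Delta_1$. Both $\Delta_j$ are non-negative, so the assertions follow from finite-dimensional Hodge theory and the surjectivity of $\pd:C_1\to C_0$ in positive depth.
\end{proof}

\begin{thm}\label{thm:canonical}
For every real $k$ there is a unique filtration $F$ with $V_\lambda\subseteq F_0$ that makes $\LL_\lambda$, with its Shapovalov form, a graded-unitary module. A vector $v$ of depth $n>0$ and type $\mu$ lies in $F_p$ if and only if
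\begin{equation}\label{eq:recursion}
t\fg[t]\,v\subseteq F_p\quad(\text{when }\eps\geqslant0)~,\qquad\qquad v\in\fu\,F_{p-1}\quad(\text{when }\eps\leqslant0)~.
\end{equation}
\end{thm}

\begin{rmk}\label{rmk:negative}
We call $F$ the \defterm{canonical filtration}. If $\lambda=0$ and $\kappa\leqslant0$, then $\eps\leqslant0$ throughout and $F$ is the PBW filtration. If $\kappa<0$, then \eqref{eq:Kostant} also excludes singular vectors of positive depth, so $V^k(\fg)$ is a graded-unitary module with associated graded $\CO$.
\end{rmk}

\begin{proof}
By Proposition \ref{prop:window}, $\pd_0^\dagger$ is injective on $C_0$ when $\eps\geqslant0$, and $\pd_1$ maps onto $C_0$ when $\eps\leqslant0$. This gives \eqref{eq:recursion}, and hence uniqueness.

For existence, suppose that $F$ has been constructed in depths less than $n$, and work in depth $n$ and type $\mu$. The spaces $C_i$ with $i\geqslant1$ are already polarized, and the maps between them decompose as above. Equation \eqref{eq:Kostant} on $C_2$ involves only these spaces, so $\pd_1^\dagger\pd_0=-\pd_0\pd_1^\dagger$ on $C_2$.

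Let $P=\pd^*\pd=\eps-\pd\pd^*$ on $C_1$. Then $P^2=\eps P$ and $\{\pd u,\pd u'\}=\{u,Pu'\}$. Since $\LL_\lambda$ is simple, $\pd$ identifies $C_0$ with $C_1/\ker P$. We have $P=P_1+P_0-P_1^\dagger$, where
\[
P_1=-\pd_1\pd_0^\dagger~,\qquad P_0=\eps-\pd_0\pd_0^\dagger+\pd_1\pd_1^\dagger~.
\]
The components of $P^2=\eps P$ are
\[
P_1^2=0~,\qquad P_0P_1=P_1(\eps-P_0)~,\qquad P_0(P_0-\eps)=P_1P_1^\dagger+P_1^\dagger P_1~.
\]
So $C_1=\im P_1^\dagger\oplus\im P_1\oplus U$ with $U=\ker P_1\cap\ker P_1^\dagger$, and this orthogonal decomposition is stable under $P_0$. Choose orthonormal bases of $\im P_1^\dagger$ and of $U$ consisting of homogeneous eigenvectors of $P_0$.

Let $u\in\im P_1^\dagger$ be a basis vector, of degree $R$ and eigenvalue $a$. Then $a(a-\eps)=\|P_1u\|^2>0$. The relation on $C_2$ gives $\pd_1^\dagger\pd_0\pd_1^\dagger=0$, so $\pd_1^\dagger u=0$ and $a\leqslant\eps$. These two inequalities force $a<0$. We assign $\pd u$ the degree $R+1$, which matches the sign of $\{\pd u,\pd u\}=(-1)^Ra$. The plane spanned by $u$ and $P_1u$ is $P$-stable, and
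\[
\pd^*\pd u=au+P_1u~,\qquad\pd P_1u=(\eps-a)\,\pd u~.
\]

On $U$ we have $P=P_0$, with eigenvalues $0$ and $\eps$. For a basis vector $u\in U$ of degree $R$ and eigenvalue $\eps\neq0$, we assign $\pd u$ the degree $R$ if $\eps>0$ and $R+1$ if $\eps<0$.

The vectors $\pd u$ of these two kinds form an orthogonal basis of $C_0$ with the required signs, and the resulting grading is $\fg$-invariant. By the formulas above, $\pd:C_1\to C_0$ raises $F$ by at most one and $\pd^*:C_0\to C_1$ preserves $F$. These are the required conditions on the negative and positive modes.
\end{proof}

\begin{lem}\label{lem:inclusion}
If $\kappa>0$, then $\fS_p\subseteq F_p$ in $L_k(\fg)$.
\end{lem}

\begin{proof}
Let $X=T_{i,(-m)}$ with $m>0$. We show that $XF_p\subseteq F_{p+d_i-1}$ by induction on depth. Each $[J^a_n,X]$ is a combination of modes of vectors of PBW degree less than $d_i$, so it raises $F$ by at most $d_i-1$. Let $v\in F_p$ have definite depth and type. If $\eps<0$ for $v$, write $v\in\fu F_{p-1}$ and commute $X$ to the right. Otherwise $\eps>0$ for $Xv$, because $X$ raises depth and preserves type. In that case we apply the first criterion in \eqref{eq:recursion}, using $J^a_nXv=XJ^a_nv+[J^a_n,X]v$.
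\end{proof}

\subsection{A vanishing theorem from the anomaly}\label{sec:anomaly}

Let $M$ be a graded-unitary module of level $\ell$. Introduce ghost modes with $[b^a_m,c^b_n]=\delta^{ab}\delta_{m+n,0}$ for $m,n\neq0$, the positive modes annihilating the vacuum. Give their Fock space the Hermitian form with $(c^a_{-n})^*=b^a_n/n$. It is polarized if $R$ counts the $b$-ghosts. Let $\mathcal C(M)$ be the $\fg$-invariant part of the tensor product of $M$ with this Fock space, and set
\[
d=\sum_{n\neq0}c^a_{-n}J^a_n-\frac{\mathrm i}2\sum_{m,n,m+n\neq0}f^{abc}:\!c^a_{-m}c^b_{-n}b^c_{m+n}\!:~.
\]
Then $d=Q+Q'$, where $Q$ and $Q'$ have $R$-degrees $0$ and $-1$, and $(\mathcal C(M),Q)=\sB(\gr M)$. Let $\Pi$ denote the ghost number.

\begin{thm}\label{thm:vanishing}
On $\mathcal C(M)$ we have $[d,d^*]=(\ell+2h^\vee)\Pi$. If $\ell>-2h^\vee$, then $H^i\sB(\gr M)=0$ for all $i>0$.
\end{thm}

\begin{physrmk}
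For $\ell=-2h^\vee$ the identity is part of the K\"ahler package of \cite{BG}. The inequality $\ell>-2h^\vee$ is the condition for the gauging to be asymptotically free.
\end{physrmk}

\begin{proof}
Put $\Omega=\sum_{n>0}n\,c^a_{-n}c^a_n$ and $\Lambda=\sum_{n>0}n^{-1}b^a_{-n}b^a_n$, so that $[\Omega,\Lambda]=\Pi$. The usual anomaly formula on the relative complex is $d^2=(\ell+2h^\vee)\Omega$. In the variables $\eta^+_n=b_n$ and $\eta^-_{-n}=nc_{-n}$ we have $[\Lambda,\eta^-_n]=\eta^+_n$ and $(\eta^-_n)^*=\eta^+_{-n}$. It follows that $[\Lambda,d]=-d^*$. This is immediate for the linear term. For the cubic term it amounts to $\frac1{lm}+\frac1{mn}+\frac1{nl}=0$ when $l+m+n=0$. Taking the commutator of $\Lambda$ with the anomaly formula proves the identity. Its component of $R$-degree zero is
\[
[Q,Q^\dagger]=[Q',Q'^\dagger]+(\ell+2h^\vee)\Pi~.
\]
For $\ell>-2h^\vee$ this is positive-definite in positive ghost number.
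\end{proof}

For any Higgs module $Y$, the inclusion $\sC(Y)^\fg\to\sB(Y\otimes\CO)$ is a quasi-isomorphism, by exactness of the Koszul complex. Tensoring with $V^{k'}(\fg)$ for $k'$ slightly less than $-h^\vee$ therefore gives the following.

\begin{cor}\label{cor:vanishing}
If $\ell>-h^\vee$, then $H^i(\fg[t],\fg;\gr M)=0$ for all $i>0$.
\end{cor}

\section{Resolutions by critical-level modules}\label{sec:critical}

For $\kappa>0$, Theorem \ref{thm:vanishing} applies to the product of $L_k(\fg)$ with any $\LL_\lambda$ of critical level. In this section we turn that vanishing into a structure theorem for $\gr^FL_k(\fg)$.

\subsection{Filtrations on Weyl modules}

Fix $\lambda$, put $\gamma=\gamma_\lambda$, and let $\VV=\VV_\lambda$ and $\LL=\LL_\lambda$ have critical level. Note that $\eps$ now depends only on the type. Set $S_\lambda=\gr^F\LL$.

We use the following results of Frenkel and Gaitsgory \cite{FG1,FG2}. The algebra $\fz={\rm End}(\VV)$ is a polynomial algebra on homogeneous generators of positive depth, $\VV$ is free over $\fz$, and $\VV/\fm\VV=\LL$, where $\fm$ is the augmentation ideal. Put $X=\fm/\fm^2$. As $C_\bullet(\VV)$ is a free $\fz$-resolution of $V_\lambda$, we have $H_i(\fu;\LL)=\Lambda^iX\otimes V_\lambda$. The connecting map
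\[
\beta:H_i(\fu;\LL)\longrightarrow X\otimes H_{i-1}(\fu;\LL)
\]
of the extension $\VV/\fm^2\VV$ is the Koszul differential.

We consider two decreasing filtrations $G$ of $C_i(\LL)$, labeled by $e\in\{0,1\}$. The subspace $G^p$ is given by $R\geqslant p$ if $e=0$, and by $-R-i\geqslant p$ if $e=1$. In both cases
\begin{equation}\label{eq:G}
\pd G^p\subseteq G^p~,\qquad\pd^*G^p\subseteq G^{p-1}~,
\end{equation}
and the symbols of $\pd$ and $\pd^*$ are $\pd_e$ and $\pm\pd_{1-e}^\dagger$. Suppose we choose a graded $\fg$-linear section $s:\LL\to\VV$, homogeneous polynomial generators $x_j$ of $\fz$, and an integer degree for each $x_j$. Then $C_\bullet(\VV)=\C[x]\otimes sC_\bullet(\LL)$ carries the product filtration, which we also call $G$.

\begin{lem}\label{lem:Weyl}
For each $e$, these choices can be made so that \eqref{eq:G} holds on $C_\bullet(\VV)$ and $\beta:H_1(\fu;\LL)\to X\otimes V_\lambda$ is an isomorphism of filtered spaces.
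\end{lem}

\begin{proof}
Suppose that the choices have been made in depths less than $n$, and work in depth $n$ and type $\mu$. Then \eqref{eq:G} holds for the maps between the $C_i(\VV)$ with $i\geqslant1$. In particular $P=\pd^*\pd=\eps-\pd\pd^*$ sends $G^pC_1(\VV)$ into $G^{p-1}$. Let $C'=\sum x_jC_\bullet(\VV)$, summed over the generators already chosen. By $\fz$-linearity \eqref{eq:G} holds on $C'$, and $C_i(\VV)/C'_i=C_i(\LL)$ for $i\geqslant1$. It remains to arrange \eqref{eq:G} for the maps between $C_1$ and $C_0$. By Proposition \ref{prop:window} there are two cases.

\emph{Case 1: $\eps=0$ or $\pd_e$ is exact.} Then $\pd$ is strict on $C_\bullet(\LL)$. Choose a filtered $\fg$-linear splitting $C_1(\LL)=B\oplus H\oplus T$, where $B$ is the space of boundaries and $B\oplus H$ is the space of cycles. Define $s(\pd u)=\pd su$ for $u\in T$.

If $H\neq0$, then $\mu=\lambda$ and $\eps=0$. Let $V''$ be the span of the vectors $x^Is(v)$ with $I\neq0$ and $v$ of positive depth. For $u\in G^pH$, write $\pd su=y+y''$ with $y\in\fm V_\lambda$ and $y''\in V''$. Since $\pd^*y=0$, we have $\pd^*y''=Psu\in G^{p-1}$. The symbol of $\pd^*$ is injective on $\gr V''$, by Proposition \ref{prop:window}(iii) applied to the terms of lowest order in $x$. Hence $y''\in G^p$. The map $u\mapsto y$ lifts $\beta$. We choose the generators of depth $n$, and their degrees, so that this map is a filtered isomorphism from $H$ onto their span tensored with $V_\lambda$.

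Now $\pd$ preserves $G$ on $C'_1$, $sT$, and $sH$. If $u\in G^pB$, then $u=\pd w$ with $w\in G^p$. Thus $su-\pd sw\in G^pC'_1$, and $\pd su\in G^p$. The condition on $\pd^*$ holds on $C'_0$, on $\fm V_\lambda$ where $\pd^*$ vanishes, and on $s(\LL)$ because $\pd^*s(\pd u)=Psu$.

\emph{Case 2: $\eps\neq0$ and $\pd_{1-e}^\dagger$ is exact.} Filtering by order in $x$ shows that $(C',\pd^*)$ is strictly exact. For $v\in G^pC_0(\LL)$ put $u=s\pd^*v\in G^{p-1}$. Then $\pd^*u$ is a cocycle in $G^{p-2}C'_2$, so $\pd^*u=\pd^*u'$ for some $u'\in G^{p-1}C'_1$, which we choose $\fg$-linearly in $v$. Define $s(v)=\eps^{-1}\pd(u-u')$. By \eqref{eq:Kostant} this lifts $v$ and satisfies $\pd^*s(v)=u-u'\in G^{p-1}$.

The symbol of $\pd^*$ is injective on $\gr C'_0$ and on $\gr C_0(\LL)$, so $G^pC_0(\VV)=(\pd^*)^{-1}G^{p-1}$. The condition on $\pd$ now follows from $PG^p\subseteq G^{p-1}$.
\end{proof}

Take $e=0$ and put $\oV=\gr_G\VV$. It carries an action of $\fg[t^{-1}]$ of degree $0$ and an action of the symbols of the positive modes, of degree $-1$. It is free over $\C[x]$, and the $x_j$ have non-negative degree. We define $E_\lambda$ to be its graded anti-linear dual, with $J^a_m$ acting as the adjoint of $J^a_{-m}$. This is a Higgs module. It has an increasing filtration, finite in each depth, whose subquotients are shifts of $S_\lambda$.

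\begin{prop}\label{prop:E}
The cohomology of $\sK(E_\lambda)$ has type $\leqslant\gamma$. The part of type $\leqslant\gamma$ in the cohomology of $\sC(E_\lambda)$ is one copy of $V_\lambda$, in cohomological degree $0$ and bidegree $(0,0)$.
\end{prop}

\begin{proof}
These complexes are dual to $\gr_GC_\bullet(\VV)$ equipped with the symbols of $\pd^*$ and $\pd$, respectively. Filter by order in $x$. Proposition \ref{prop:window} gives the first assertion, and also the second in types $<\gamma$.

For type $\gamma$, grade $X$ by $R$ through $H_1(\fu;\LL)$. By Lemma \ref{lem:Weyl}, $\beta$ preserves $G$ in every homological degree and for both values of $e$. So $\beta$ neither lowers nor raises $R$, and it equals its own symbol. The first page of the spectral sequence is therefore the Koszul complex $\Sym X\otimes\Lambda X\otimes V_\lambda$, whose homology is $V_\lambda$.
\end{proof}

\subsection{Truncation by the Casimir eigenvalue}

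Let $\CD$ be the derived category of Higgs modules. We have
\[
\Hom_\CD(\CO\otimes V_\mu\langle n,r\rangle,Y[i])=\Hom_\fg(V_\mu,H^i\sC(Y)_{n,r})~.
\]
Indeed, the Chevalley resolution of $V_\mu\langle n,r\rangle$, modulo its part of negative depth, is a finite projective resolution by non-negatively graded $\fg[t]$-modules. In the lowest depth where $H^\bullet(Y)$ is nonzero, it agrees with both $H^\bullet\sC(Y)$ and $H^\bullet\sK(Y)$. So the modules $\CO\otimes V_\mu\langle n,r\rangle$ with $n,r\geqslant0$ are compact generators of $\CD$.

Let $\CD_{\leqslant\gamma}$ be the localizing subcategory generated by those with $\gamma_\mu\leqslant\gamma$. It consists exactly of the complexes $Y$ for which $H^\bullet\sK(Y)$ has type $\leqslant\gamma$. To see this, filter the Koszul resolution $\CO\otimes\sK(Y)\to Y$ by the depth of $\sK(Y)$. The cohomology of an object of $\CD_{\leqslant\gamma}$ has finitely many weights in each $R$-degree.

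Bousfield localization \cite{Nee} gives a natural map $\tau_{\leqslant\gamma}Y\to Y$ with source in $\CD_{\leqslant\gamma}$. It is characterized by inducing an isomorphism on $H^\bullet\sC$ in types $\leqslant\gamma$. The complex $Y$ is the homotopy colimit of these truncations, as $\gamma$ runs through the discrete set of Casimir eigenvalues.

For the rest of this section, let $\kappa>0$ and set
\[
Y=\gr^FL_k(\fg)~,\qquad Z_\gamma=\Cone(\tau_{<\gamma}Y\to\tau_{\leqslant\gamma}Y)~.
\]

\begin{prop}\label{prop:layers}
For all $\gamma$ and $n$ there is a morphism $Z_\gamma\to Z'$ that is a quasi-isomorphism in depths $\leqslant n$, where $Z'$ is a finite iterated extension of objects $E_\lambda\langle j,r\rangle[i]$ with $\gamma_\lambda=\gamma$ and $i,j,r\geqslant0$. In particular $H^i(Z_\gamma)=0$ for $i>0$.
\end{prop}

\begin{proof}
The cohomology of $\sC(Z_\gamma)$ has type $\geqslant\gamma$. Let $N$ be its part of type $\gamma$, and $N_j$ the part of $N$ in depth $j$. We first show that each $N_j$ is finite-dimensional and lies in cohomological degrees $\leqslant0$.

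For any $Y'$ and $Y''$, filtering $\sB(Y'\otimes Y'')$ by the depth of $\sK(Y'')$ gives a spectral sequence with first page $(H^\bullet\sC(Y')\otimes H^\bullet\sK(Y''))^\fg$. Let $\gamma_\lambda=\gamma$. By Proposition \ref{prop:window}, $H^\bullet\sC(S_\lambda)$ has type $\geqslant\gamma$ and $H^\bullet\sK(S_\lambda)$ has type $\leqslant\gamma$. Hence $\sB(-\otimes S_\lambda)$ kills both $\tau_{<\gamma}Y$ and the cone of $\tau_{\leqslant\gamma}Y\to Y$. We obtain a spectral sequence
\[
(N\otimes H^\bullet\sK(S_\lambda))^\fg\Longrightarrow H^\bullet\sB(Z_\gamma\otimes S_\lambda)=H^\bullet\sB(Y\otimes S_\lambda)~.
\]
The abutment is finite-dimensional in each depth, and it vanishes in positive degrees by Theorem \ref{thm:vanishing}. By Proposition \ref{prop:window}(iii), the part of $H^\bullet\sK(S_\lambda)$ of type $\gamma$ consists of $V_\lambda$ in depth zero and of classes of positive depth and negative degree. Suppose the claim holds below depth $j$. In depth $j$, all terms other than $(N_j\otimes V_\lambda)^\fg$ are then finite-dimensional and of degree $\leqslant-1$. They cannot cancel a class of positive degree. Varying $\lambda$ proves the claim for $N_j$.

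For a $\fg$-module $V$, let $I(V)$ be the graded coinduced $\fg[t]$-module, with $\fp$ acting by zero. It satisfies $H^\bullet\sC(I(V))=V$. By Proposition \ref{prop:E}, the natural map $E_\lambda\to I(V_\lambda)$ identifies $E_\lambda$ with $\tau_{\leqslant\gamma}I(V_\lambda)$. So $\tau_{\leqslant\gamma}I(N_j)$ is a finite sum of objects $E_\lambda\langle j,r\rangle[i]$ with $i\geqslant0$.

Put $Z^0=Z_\gamma$. Suppose we have $Z^j\in\CD_{\leqslant\gamma}$ such that the part of $H^\bullet\sC(Z^j)$ of type $\leqslant\gamma$ is $N_{\geqslant j}$. Then $H^\bullet(Z^j)$ vanishes below depth $j$ and equals $N_j$ in depth $j$. A $\fg$-linear projection of $\sK(Z^j)$ onto its cohomology in depth $j$ gives, by coinduction, a morphism
\[
Z^j\simeq\CO\otimes\sK(Z^j)\longrightarrow\sK(Z^j)\longrightarrow I(N_j)~.
\]
It lifts to $Z^j\to\tau_{\leqslant\gamma}I(N_j)$, and we let $Z^{j+1}$ be the cocone of the lift. Finally, take $Z'=\Cone(Z^{n+1}\to Z_\gamma)$.
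\end{proof}

We now identify the bottom layer. Define $1$-cocycles of $\fg[t]$ with values in $\CO$ by
\[
\vartheta_{i,j}(J^a_m)=m\,\frac{\pd p_{i,j}}{\pd J^a_{-m}}\quad(m>0)~,\qquad\vartheta_{i,j}(\fg)=0~.
\]
The vector $J^a_mT_{i,j}$ vanishes at the critical level. At level $k$ it therefore has PBW degree less than $d_i$, with symbol $\kappa\,\vartheta_{i,j}(J^a_m)$ in degree $d_i-1$. Consequently $\gr^\fS L_k(\fg)$ is a quotient of the differential algebra and Higgs module
\[
\CP=\big(\CO/(p_{i,j})\big)[y_{i,j}]~,\qquad J^a_m\,y_{i,j}=\kappa\,\vartheta_{i,j}(J^a_m)~,
\]
where $y_{i,j}$ has bidegree $(d_i+j,d_i-1)$ and maps to the class of $T_{i,j}$. Lemma \ref{lem:inclusion} gives a morphism $\CP\to Y$.

\begin{prop}\label{prop:bottom}
This morphism identifies $\CP$ with $\tau_{\leqslant0}Y$.
\end{prop}

\begin{proof}
The $p_{i,j}$ form a regular sequence \cite{EF}, so $\CP$ is resolved by $\CO[y_{i,j}]\otimes\Lambda(\xi_{i,j})$ with $\xi_{i,j}\mapsto p_{i,j}$. Filtering by the degree in $y$ and $\xi$ shows that $\CP\in\CD_{\leqslant0}$. By \cite[Section 1]{FGT}, $H^\bullet(\fg[t],\fg;\CO)$ is the free graded-commutative algebra on the $p_{i,j}$ and $\vartheta_{i,j}$. In the spectral sequence of the same filtration, the first differential is $\xi\mapsto p$, $y\mapsto\kappa\vartheta$. Hence $H^\bullet(\fg[t],\fg;\CP)=\C$. By Proposition \ref{prop:window}(i), also $H^\bullet(\fg[t],\fg;Y)=\C$. Both are spanned by the vacuum.
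\end{proof}

\section{Rational supports}\label{sec:support}

From now on $\fg=\fsl_N$. We introduce a condition on $\fg[t]$-modules that separates the boundary admissible algebras from the layers $Z_\gamma$ with $\gamma>0$.

\subsection{Rational modules}

Let $\varpi={\rm diag}(1,0,\dots,0)-\frac1N$. Roots take the values $0,\pm1$ on $\varpi$, whereas no fundamental weight takes an integral value. Put $\varpi_n=\varpi t^n$ and $\CB=\C[\varpi_1,\varpi_2,\dots]$. We record a character of $\CB$ by the power series
\[
\Psi(x)=\exp\Big(-\sum_{n>0}\varpi_nx^n/n\Big)~.
\]
A vector of weight $\nu$ in the evaluation module $V_\mu(z)$ has $\Psi=(1-zx)^{\nu(\varpi)}$.

Let $\Rat_m$ be the set of series that are ratios of polynomials of degree at most $m$. Membership is a rank condition on the coefficients of $\Psi$, so $\Rat_m$ is Zariski closed. Its ideal $\fa_m\subset\CB$ is homogeneous and stable under complex conjugation. We use the Nullstellensatz in the following form: in a commutative $\C$-algebra of countable dimension, an element killed by every character is nilpotent.

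\begin{dfn}
Let $A$ be a commutative algebra of countable dimension with a homomorphism $\CB\to A$, so that each character $a$ of $A$ determines a series $\Psi_a$. An $A\otimes\CB$-module $M$ is \defterm{rational over $A$} if there is an $m$ such that $\Psi/\Psi_a\in\Rat_m$ for every character $(a,\Psi)$ vanishing on $\Ann M$. When $A=\C$ and $\Psi_a=1$, we say that $M$ is \defterm{rational}. This means that, for some $m$, each element of $\fa_m$ is nilpotent on $M$.
\end{dfn}

Rationality over $A$ passes to subquotients and finite extensions. If $M$ is rational over $A$ and $D$ is rational, then $D\otimes M$ and $\Hom(D,M)$ are rational over $A$, since the series multiply or divide. The modules $\fg[t]$ and $\fp$ are rational, because $\varpi_n$ acts on each of their weight spaces by $0$ or $\pm t^n$. Hence each $\CO_r$ and each $\CP_r$ is rational.

\begin{lem}\label{lem:criteria}
Let $M$ be a $\fg[t]$-module with finitely many weights and a commuting action of $A$. Then $M$ is rational over $A$ in each of the following cases:
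\begin{itemize}
\item[(i)] $M$ is generated by weight spaces that are rational over $A$;
\item[(ii)] the space of $\fn_+[t]$-invariants in $M$ is rational over $A$.
\end{itemize}
\end{lem}

\begin{proof}
In case (i), let $M'$ be the sum of the generating weight spaces. By the PBW theorem, $M$ is a finite sum of quotients of modules $\fn_-[t]^{\otimes i}\otimes\fn_+[t]^{\otimes j}\otimes M'$. In case (ii), use descending induction on the weight. Modulo invariants, a weight space embeds in the space of linear maps from $\fn_+[t]$ to the higher weight spaces.
\end{proof}

\subsection{Boundary admissible algebras have rational support}

\begin{prop}\label{prop:rational}
Let $L=L_k(\fsl_N)$ with $k$ boundary admissible. Every graded $\fg[t]$-submodule of $L$ with finitely many weights is rational.
\end{prop}

\begin{proof}
Let $\widehat L$ be the completion of $L$ with respect to depth. We first show that a finite-dimensional simple $\fg[t]$-submodule of $\widehat L$ is trivial. Such a module has the form $\bigotimes_iV_{\mu_i}(z_i)$ with distinct $z_i$. By Frobenius reciprocity its embedding defines a nonzero conformal block for $V^k(\fg)$ on $\mathbb P^1$, with $L$ at $\infty$ and $\VV_{\mu_i}$ at $z_i$. Let $I$ be the maximal ideal of $V^k(\fg)$. A correlation function with one insertion $v(z)$, $v\in I$, is a rational function of $z$ \cite[Chapters 9--10]{FBZ}. Its expansion at $\infty$ is zero, so its expansion at $z_i$ is zero. Thus the block vanishes on $I\cdot\VV_{\mu_i}$, this submodule is proper, and $\LL_{\mu_i}$ is an $L$-module. At an admissible level $-N+p/q$ this requires $\mu_i(\theta^\vee)\leqslant p-N$, where $\theta$ is the highest root \cite{Ara}. Here $p=N$, so $\mu_i=0$.

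By Lemma \ref{lem:criteria}(ii), it suffices to show that the space $L^\mu$ of $\fn_+[t]$-invariants of weight $\mu$ is rational. Recall that a $\fg$-finite vector which is killed by $\fn_+[t]$ and is an eigenvector of $\fh[t]$ generates a quotient of a local Weyl module, and that local Weyl modules are finite-dimensional \cite{CP,CFK}.

Since $L$ is simple, a $\fg[t]$-linear map into $L$ is determined by its vacuum component. The vectors of $L^\mu$ killed by $t\fh[t]$ correspond to maps from a single local Weyl module, so they form a finite-dimensional space. By the graded Nakayama lemma, the graded dual of $L^\mu$ is finitely generated over $U(t\fh[t])$. Every character of $U(t\fh[t])$ vanishing on $\Ann L^\mu$ therefore has an eigenvector $\xi$ in the completion of $L^\mu$. Let $\Psi_\xi$ be its series.

The module $U(\fg[t])\xi\subset\widehat L$ is finite-dimensional. By the proof of Lemma \ref{lem:criteria}(i), each of its series $\Psi$ satisfies $\Psi/\Psi_\xi\in\Rat_m$, with $m$ depending only on $\mu$. It contains a simple submodule, which is trivial and so has $\Psi=1$. Hence $\Psi_\xi\in\Rat_m$, and each element of $\fa_m$ is nilpotent on $L^\mu$.
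\end{proof}

\subsection{Divisibility of the higher layers}

\begin{lem}\label{lem:divisible}
Let $\lambda\neq0$. For all $r$ and $m$ there are finitely many homogeneous $\delta_i\in\fa_m$ such that $\sum_i\delta_i(E_\lambda)_r=(E_\lambda)_r$.
\end{lem}

\begin{proof}
We work with the dual module $\oV$, viewed as a $\fg[t]$-module by exchanging $t$ and $t^{-1}$. We must find $\delta_i$ with no common kernel on $\oV_r$. Put $\gamma=\gamma_\lambda$. By Proposition \ref{prop:E}:
\begin{itemize}
\item[(a)] the kernel of the map $\oV_r\to\Hom(\fp,\oV_{r-1})$, given by the symbols of the positive modes, has type $\leqslant\gamma$;
\item[(b)] $\oV_0$ is generated by $V_\lambda$, and $\oV_r$ for $r>0$ is generated by vectors of type $>\gamma$.
\end{itemize}
By (a), each $\oV_r$ has finitely many weights.

Let $A\subset\C[x]$ be generated by the $x_j$ of $R$-degree zero, and let $v_\lambda\in V_\lambda$ be the highest weight vector. By Proposition \ref{prop:window}, $(S_\lambda)_0$ has type $<\gamma$ in positive depth. So the weight space of $\oV_0$ of weight $\lambda$ is the free module $Av_\lambda$. The action of $\CB$ on it defines a homomorphism $\CB\to A$, and $\oV_0$ is rational over $A$ by Lemma \ref{lem:criteria}(i). For $r>0$, the weight spaces of $\oV_r$ with dominant weight $\mu$ and $\gamma_\mu>\gamma$ embed in $\Hom(\fp,\oV_{r-1})$ by (a), and they generate $\oV_r$ by (b). By induction, $\oV_r$ is rational over $A$, say with bound $m'$.

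Choose a fundamental weight $\omega$ such that $\lambda-\omega$ is dominant. Since $\VV=U(\fu)\otimes V_\lambda$, there is a map of current algebra modules
\[
\VV\longrightarrow V_{\lambda-\omega}(0)\otimes V_\omega(1)
\]
that sends $v_\lambda$ to the product of the highest weight vectors. The target has type $\leqslant\gamma$, so by (b) the map factors through $\oV_0$. Therefore the kernel of $\CB\to A$ vanishes at $\Psi=(1-x)^{\omega(\varpi)}$. This series is not a rational function, so some element of $\fa_{m+m'}$ has nonzero image $f\in A$.

Every character $(a,\Psi)$ that vanishes on both $\Ann\oV_r$ and $\fa_m$ has $\Psi_a\in\Rat_{m+m'}$, and hence kills $f$. So a power of $f$ acts on $\oV_r$ as a finite sum $\sum_ig_i\delta_i$, with $g_i\in A\otimes\CB$ and homogeneous $\delta_i\in\fa_m$. As $\oV_r$ is free over the domain $A$, the element $f$ acts injectively. The $\delta_i$ thus have no common kernel.
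\end{proof}

\begin{cor}\label{cor:noquotient}
If $\kappa>0$ and $\gamma>0$, then $H^0(Z_\gamma)_r$ has no nonzero rational quotient.
\end{cor}

\begin{proof}
Given $m$, choose one finite family $\delta_i\in\fa_m$ that works in Lemma \ref{lem:divisible} for all $\lambda$ with $\gamma_\lambda=\gamma$ and all $R$-degrees up to $r$. The complexes $Z$ with $H^{>0}(Z)=0$ and $\sum_i\delta_iH^0(Z)_r=H^0(Z)_r$ are closed under extensions. They therefore include every $Z'$ in Proposition \ref{prop:layers}. In a given depth the condition involves only finitely many depths, so it holds for $Z_\gamma$. It passes to quotients of $H^0(Z_\gamma)_r$. A quotient on which the commuting operators $\delta_i$ are nilpotent must then be zero.
\end{proof}

\section{Graded unitarity at boundary admissible level}\label{sec:main}

\subsection{Affine vertex algebras}

\begin{thm}\label{thm:main}
Let $k=-N+N/q$ with $q\geqslant1$ coprime to $N$. Then the standard and canonical filtrations of $L=L_k(\fsl_N)$ coincide. Consequently $\fS$ makes $L$ a graded-unitary vertex algebra, and it is the only such filtration whose first step contains the currents.
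\end{thm}

\begin{physrmk}
Granting that $L$ is the VOA of $D_q({\rm SU}(N))$, its physical $\mathfrak R$-filtration must be the standard one. The Macdonald index is then the bigraded character of $\gr^\fS L$, with no further assumption.
\end{physrmk}

\begin{proof}
Let $Y^\gamma\subseteq Y$ be the image of $H^0(\tau_{\leqslant\gamma}Y)$. These submodules exhaust $Y$, and by Proposition \ref{prop:bottom} the image of $\gr^\fS L$ is $Y^0$.

Suppose that $Y\neq Y^0$. Take the least $r$ with $Y_r\neq Y^0_r$, and then the least $\gamma$ with $Y^\gamma_r\neq Y^0_r$. By Proposition \ref{prop:layers} we have $H^1(\tau_{<\gamma}Y)=0$, so $Y^\gamma_r/Y^0_r$ is a quotient of $H^0(Z_\gamma)_r$. On the other hand, $Y^\gamma_r$ has finitely many weights, and so does $F_{r-1}$ by the choice of $r$. The preimage of $Y^\gamma_r$ in $F_r$ is therefore rational by Proposition \ref{prop:rational}. Hence $Y^\gamma_r/Y^0_r$ is rational, contradicting Corollary \ref{cor:noquotient}.

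Thus $F_p=\fS_p+F_{p-1}$ for all $p$, and $F=\fS$. This filtration is good and $\rho$-stable because $\fS$ is, and polarized because $F$ is. Any graded-unitary filtration whose first step contains the currents makes $L$ a graded-unitary module, and so equals $F$ by Theorem \ref{thm:canonical}.
\end{proof}

The same notion of support excludes all other levels, including those that pass the determinant tests of \cite{ABLR,Kul}.

\begin{thm}\label{thm:converse}
Let $k\neq-N$ be real. If $\fS$ makes $L=L_k(\fsl_N)$ graded unitary, then $k$ is boundary admissible.
\end{thm}

\begin{proof}
By Theorem \ref{thm:canonical} we have $\fS=F$. The quadratic Casimir field lies in $\fS_1$, so $\kappa>0$ by Remark \ref{rmk:negative}. Let $M\subseteq L$ be a graded $\fg[t]$-submodule with finitely many weights. Then $\eps>0$ on $M$ in all large depths, and \eqref{eq:recursion} gives $M\subseteq F_p$ for some $p$. Since $F_p=\fS_p$ is an iterated extension of quotients of the $\CP_r$, the module $M$ is rational.

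Consider the space of coinvariants
\[
X=\big(L\otimes(\C^N)^{\otimes N}\otimes\C[z_1,\dots,z_N]\big)_{\fg[t^{-1}]}~,
\]
where $t^{-1}$ acts on the $i$th copy of $\C^N$ as $z_i$. It is a nonzero graded quotient of $\C[z_1,\dots,z_N]$. By Suzuki's construction (\cite{Suz}; see also \cite[Section 5]{Prz}), applied to the product of $L$ with a Heisenberg vacuum module, $X$ is a module over the rational Cherednik algebra of $S_N$ with parameter $\pm1/\kappa$. In particular its support in $\C^N$ is translation invariant.

Suppose that the support is not contained in the diagonal $z_1=\dots=z_N$. Then it contains a point whose coordinates are nonzero and not all equal. This gives a nonzero $\fg[t]$-linear map $\bigotimes_i\C^N(z_i)\to\widehat L$. Every series occurring in the source has the form $\prod_i(1-z_ix)^{a_i}$ with $a_i\in\Z-\frac1N$. It is not a rational function, since fewer than $N$ of the $z_i$ take any given value. The homogeneous components of the image thus span a graded submodule of $L$ that has finitely many weights and is not rational. This is a contradiction.

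So $X$ is supported on the diagonal. After removing the center of mass, it gives a nonzero finite-dimensional module over the Cherednik algebra of type $A_{N-1}$. Such modules exist only when the parameter is a rational number with denominator exactly $N$ \cite{BEG}. Hence $\kappa=N/q$ with $q\geqslant1$ coprime to $N$.
\end{proof}

\subsection{Principal W-algebras}

Keep $k=-N+N/q$ and $L=L_k(\fsl_N)$, and let $L_1=L_1(\fsl_N)$. The latter is unitary, so it is a graded-unitary module concentrated in $R$-degree zero. By the coset theorem of Arakawa, Creutzig, and Linshaw \cite{ACL},
\[
\CW=(L\otimes L_1)^{\fg[t]}\cong\CW_{-N+N/(N+q)}(\fsl_N)~,
\]
where the right-hand side is the simple principal W-algebra. We restrict the conjugation, the invariant form, and the filtration $F$ from $L\otimes L_1$ to $\CW$.

\begin{thm}\label{thm:W}
These data make $\CW$ a graded-unitary vertex algebra. The filtration $F$ is the one in which the strong generator of conformal weight $d$ has weight $d-1$, for $2\leqslant d\leqslant N$.
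\end{thm}

\begin{rmk}
The filtration on $L_1$ is not good, so the results of \cite{BG} give only weak graded unitarity of $\CW$. To prove goodness we need the following strengthening of the argument for Theorem \ref{thm:main}.
\end{rmk}

\begin{lem}\label{lem:H0}
For $\gamma>0$ we have $H^0(Z_\gamma)=0$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:noquotient}, it suffices to show for every $\gamma$ that $T=\tau_{\leqslant\gamma}Y$ has rational cohomology in each $R$-degree and each cohomological degree. Put $K_r=\sK(T)_r$, and replace $T$ by $\CO\otimes\sK(T)$. Then $T_r$ has a subcomplex $T'_r$, filtered by the $\CO_j\otimes K_{r-j}$ with $1\leqslant j\leqslant r$, and the quotient is $K_r$. We prove by induction on $r$ that the cohomology of $K_r$ is bounded below and rational in each degree.

By Theorem \ref{thm:main}, $Y_r$ is a quotient of $\CP_r$ and hence rational. So $B=\Cone(T'_r\to Y_r)$ has both properties, by induction. The map $K_r\to B$ is an isomorphism on $H^\bullet\sC$ in types $\leqslant\gamma$, and $H^\bullet(K_r)$ has type $\leqslant\gamma$. If $H^i(B)=0$ for $i<i_0$, then the same holds for $K_r$: otherwise a class of least depth in these degrees would survive to $H^\bullet\sC(K_r)$.

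For $\gamma_\mu\leqslant\gamma$, let $W_\mu$ be the global Weyl module, that is, the universal $\fg$-locally finite $\fg[t]$-module generated by an $\fn_+[t]$-invariant vector of weight $\mu$. The algebra $A=U(t\fh[t])$ acts on it from the right, and it is rational over $A$ by Lemma \ref{lem:criteria}(i). Write $\Ext^j(W_\mu,M)$ for $H^j(\fg[t],\fg;\Hom(W_\mu,M))$, computed with graded cochains. Since $W_\mu$ has type $\leqslant\gamma$, filtering it by depth shows that $\Ext^\bullet(W_\mu,K_r)=\Ext^\bullet(W_\mu,B)$.

If $M$ is rational, then $\Ext^j(W_\mu,M)$ is rational for the action of $\CB\subset A$. Indeed, the Hochschild--Serre spectral sequence for the subalgebra $\varpi t\C[t]\subset t\fg[t]$ has the terms
\[
\Ext^b_\CB\big(\Lambda^a(t\fg[t]/\varpi t\C[t])\otimes W_\mu,\,M\big)~.
\]
The first argument is rational over $A$ and the second is rational, and the annihilators of both act by zero.

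Now use the spectral sequence $\Ext^j(W_\mu,H^i(K_r))\Rightarrow\Ext^{i+j}(W_\mu,B)$, whose abutment is rational in each degree. If $H^{i'}(K_r)$ is rational for all $i'<i$, it shows that $\Ext^0(W_\mu,H^i(K_r))$ is rational. This is the space of $\fn_+[t]$-invariants of weight $\mu$ in $H^i(K_r)$. So $H^i(K_r)$ is rational by Lemma \ref{lem:criteria}(ii).
\end{proof}

\begin{lem}\label{lem:onto}
The map $(\CP\otimes L_1)^{\fg[t]}\to(Y\otimes L_1)^{\fg[t]}$ is surjective.
\end{lem}

\begin{proof}
By Proposition \ref{prop:bottom}, it suffices to show that $H^0(\fg[t],\fg;Z_\gamma\otimes L_1)=0$ for $\gamma>0$. Fix $n$, and work modulo the Serre subcategory of Higgs modules that vanish in depths $\leqslant n$.

Consider a nonzero map between two of the modules $S_\lambda\langle j,r\rangle$ with $\gamma_\lambda=\gamma$ and $j\leqslant n$. In the least depth where it is nonzero, it induces a nonzero map from $H^0\sK$ of the source to $H^0\sC$ of the target. By Proposition \ref{prop:window}, these have a common type only in the lowest depth of each module. So source and target coincide, and the map is a scalar. It follows that the finite iterated extensions of these modules form a subcategory closed under kernels and cokernels \cite[Section 1.2]{Rin}.

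This subcategory contains the shifts of the $E_\lambda$. By Proposition \ref{prop:layers} it contains every $H^i(Z_\gamma)$. Corollary \ref{cor:vanishing}, at level $-N+1$, now shows that $H^{>0}(\fg[t],\fg;H^i(Z_\gamma)\otimes L_1)$ vanishes in depths $\leqslant n$. Since $H^i(Z_\gamma)=0$ for $i\geqslant0$ by Proposition \ref{prop:layers} and Lemma \ref{lem:H0}, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
By Corollary \ref{cor:vanishing} we have $\gr\CW=(Y\otimes L_1)^{\fg[t]}$.

We first show that $F$ is polarized, by the harmonic argument of \cite[Section 4.1]{BG}. Let $M=L\otimes L_1\otimes V^{k'}(\fg)$ with $k'=-2N-k-1$. By Remark \ref{rmk:negative} this is a graded-unitary module of level $-2N$. We regard $\CW$ as a subspace of $\mathcal C(M)$. It is killed by $d$ and $d^*$, and by Section \ref{sec:anomaly} its associated graded maps isomorphically onto the cohomology of $Q$. Since $[d,d^*]=0$, we have
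\[
[Q,Q^\dagger]=[Q',Q'^\dagger]=\tfrac12[d,d^\dagger]~.
\]
The kernel $\mathcal H$ of this operator is $R$-graded and is killed by $d$ and $d^*$. The orthogonal projection $\pi:\CW\to\mathcal H$ preserves $F$ and is an isomorphism on associated graded spaces. As $w-\pi w$ is $d$-exact for $w\in\CW$, the map $\pi$ also preserves $\{-,-\}$. Hence $F$ is polarized on $\CW$.

We next compute $(\CP\otimes L_1)^{\fg[t]}$. By Remark \ref{rmk:negative}, $S_0$ is a quotient of $\CO/(p_{i,j})$. The two have the same character, so they are equal. By Corollary \ref{cor:vanishing}, $H^\bullet(\fg[t],\fg;S_0\otimes L_1)$ lies in degree zero. Its character is therefore the Euler characteristic
\[
{\rm ch}(L_1^\fg)\cdot\prod_{d=2}^N\prod_{j\geqslant0}(1-x^{d+j})=1~.
\]
The equality follows from the lattice realization of $L_1$ and the Weyl denominator formula. Filtering $\CP$ by degree in the $y_{i,j}$, we conclude that reduction modulo $\fp$ is an isomorphism of bigraded vertex algebras
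\[
(\CP\otimes L_1)^{\fg[t]}\xrightarrow{\ \sim\ }\C[y_{i,j}]\otimes L_1^{\fg[t]}=\C[y_{i,j}]~.
\]

By Lemma \ref{lem:onto}, $\gr\CW$ is a quotient of this algebra. It is therefore commutative, which means that $F$ is good. Moreover, it is generated as a differential algebra by elements of bidegree $(d,d-1)$, one for each $2\leqslant d\leqslant N$. In conformal weight $d$, derivatives and products of fields of lower weight lie in $F_{d-2}$. These elements can thus be taken to be the symbols of the usual strong generators.
\end{proof}

\subsection{Conformal gaugings}

Relative semi-infinite cohomology preserves graded unitarity when the gauged currents lie in $\mathfrak R_1$ and are conjugated according to the compact real form \cite[Theorem 4.1]{BG}. Theorem \ref{thm:main} supplies strongly coupled matter satisfying these hypotheses.

\begin{cor}
Let $\mathcal V$ be a tensor product of symplectic bosons and of algebras $L_{-N_i+N_i/q_i}(\fsl_{N_i})$ with $\gcd(N_i,q_i)=1$. Let a compact semisimple Lie algebra with complexification $\mathfrak l$ act on $\mathcal V$ through the compact flavor symmetry, with level $-2h^\vee$ on each simple factor. Then $H^{\frac\infty2+\bullet}(\widehat{\mathfrak l}_{-2h^\vee},\mathfrak l,\mathcal V)$ is a graded-unitary vertex algebra.
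\end{cor}

\begin{thebibliography}{ABLR}

\bibitem[ABLR]{ABLR} A. Arabi Ardehali, C. Beem, M. Lemos, and L. Rastelli, \emph{Graded unitarity in the SCFT/VOA correspondence}, arXiv:2507.23781.

\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig, and A. Linshaw, \emph{W-algebras as coset vertex algebras}, Invent. Math. \textbf{218} (2019).

\bibitem[Ara]{Ara} T. Arakawa, \emph{Rationality of admissible affine vertex algebras in the category $\mathcal O$}, Duke Math. J. \textbf{165} (2016).

\bibitem[BEG]{BEG} Yu. Berest, P. Etingof, and V. Ginzburg, \emph{Finite-dimensional representations of rational Cherednik algebras}, Int. Math. Res. Not. (2003).

\bibitem[BG]{BG} C. Beem and N. Garner, \emph{On the semi-infinite cohomology of graded-unitary vertex algebras}, arXiv preprint, September 2025.

\bibitem[BK]{BK} C. Beem and H. Kulkarni, \emph{Towards a classification of graded unitary $\mathcal W_3$ algebras}, arXiv:2602.15944.

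\bibitem[BLL+]{BLL} C. Beem, M. Lemos, P. Liendo, W. Peelaers, L. Rastelli, and B. van Rees, \emph{Infinite chiral symmetry in four dimensions}, Comm. Math. Phys. \textbf{336} (2015).

\bibitem[BR]{BR} C. Beem and L. Rastelli, \emph{Vertex operator algebras, Higgs branches, and modular differential equations}, JHEP \textbf{08} (2018), 114.

\bibitem[CFK]{CFK} V. Chari, G. Fourier, and T. Khandai, \emph{A categorical approach to Weyl modules}, Transform. Groups \textbf{15} (2010).

\bibitem[CM]{CM} V. Chari and A. Moura, \emph{Spectral characters of finite-dimensional representations of affine algebras}, J. Algebra \textbf{279} (2004).

\bibitem[CP]{CP} V. Chari and A. Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory \textbf{5} (2001).

\bibitem[CS]{CS} C. C\'ordova and S.-H. Shao, \emph{Schur indices, BPS particles, and Argyres--Douglas theories}, JHEP \textbf{01} (2016), 040.

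\bibitem[EF]{EF} D. Eisenbud and E. Frenkel, appendix to M. Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. \textbf{145} (2001).

\bibitem[FBZ]{FBZ} E. Frenkel and D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A \textbf{7}, Suppl. 1A (1992).

\bibitem[FG1]{FG1} E. Frenkel and D. Gaitsgory, \emph{Weyl modules and opers without monodromy}, Progr. Math. \textbf{279} (2010); arXiv:0706.3725.

\bibitem[FG2]{FG2} E. Frenkel and D. Gaitsgory, \emph{Local geometric Langlands correspondence: the spherical case}, Adv. Stud. Pure Math. \textbf{54} (2009).

\bibitem[FGT]{FGT} S. Fishel, I. Grojnowski, and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. \textbf{168} (2008).

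\bibitem[FGZ]{FGZ} I. Frenkel, H. Garland, and G. Zuckerman, \emph{Semi-infinite cohomology and string theory}, Proc. Nat. Acad. Sci. U.S.A. \textbf{83} (1986).

\bibitem[Hai]{Hai} M. Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. \textbf{149} (2002).

\bibitem[KLS]{KLS} M. J. Kang, C. Lawrie, and J. Song, \emph{One ring to rule them all: syzygy maximization for Argyres--Douglas}, arXiv:2610.33151.

\bibitem[KP]{KP} V. Kac and D. Peterson, \emph{Unitary structure in representations of infinite-dimensional Lie algebras and a convexity theorem}, Invent. Math. \textbf{76} (1984).

\bibitem[Kul]{Kul} H. Kulkarni, \emph{Graded unitarity constraints on simply-laced affine Kac--Moody algebras}, arXiv:2611.17403.

\bibitem[Kum]{Kum} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

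\bibitem[Li]{Li} H. Li, \emph{Vertex algebras and vertex Poisson algebras}, Commun. Contemp. Math. \textbf{6} (2004).

\bibitem[Nee]{Nee} A. Neeman, \emph{Triangulated categories}, Princeton University Press, 2001.

\bibitem[Prz]{Prz} T. Przezdziecki, \emph{Suzuki functor at the critical level}, arXiv:1810.12226.

\bibitem[Rin]{Rin} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976).

\bibitem[Son]{Son} J. Song, \emph{Macdonald index and chiral algebra}, JHEP \textbf{08} (2017), 044.

\bibitem[Suz]{Suz} T. Suzuki, \emph{Double affine Hecke algebras, conformal coinvariants and Kostka polynomials}, C. R. Math. Acad. Sci. Paris \textbf{343} (2006).

\bibitem[SV]{SV} W. Schmid and K. Vilonen, \emph{Hodge theory and unitary representations of reductive Lie groups}, in Frontiers of Mathematical Sciences, International Press, 2011.

\bibitem[Tel]{Tel} C. Teleman, \emph{Lie algebra cohomology and the fusion rules}, Comm. Math. Phys. \textbf{173} (1995).

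\bibitem[XY]{XY} D. Xie and W. Yan, \emph{Schur sector of Argyres--Douglas theory and $W$-algebra}, arXiv:1904.09094.

\bibitem[XYY]{XYY} D. Xie, W. Yan, and S.-T. Yau, \emph{Chiral algebra of Argyres--Douglas theory from M5 brane}, arXiv:1604.02155.

\end{thebibliography}

\end{document}
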